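\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tdeg}{\deg_{\pm}}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{The Threshold Degree of Almost Every Boolean Function\\ and a Lindeberg Comparison for Margin Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves the conjecture of Wang and Williams, and of Aspnes, Beigel, Furst and Rudich, that almost every Boolean function of $n$ variables has threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. The previous upper bound was $n/2+O(\sqrt{n\log n})$. We show that the functions needing degree above $\lceil n/2\rceil$ have density $\exp(-2^{n/2+o(n)})$. Following the analysis of the maximum $\ell_1$-margin by Liang and Sur, we encode separability in a convex residual and modify that residual one sample at a time. The outcome is a comparison inequality with no error term, valid for every deterministic design: classifying all samples under random labels costs no more than interpolating slightly more than half of them. For polynomial features, the interpolation problem is settled through the erasure threshold of Reed--Muller codes. The method also covers adversarially biased labels, shows that $(1/2+o(1))2^n$ monomials suffice for almost every function, and gives the exponential growth rate of the number of polynomial threshold functions of degree near $n/2$.
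\end{abstract}

\section{Introduction}\label{sec:intro}

A real polynomial $g$ \emph{sign-represents} a function $f:\{0,1\}^n\to\{\pm1\}$ if $f(x)g(x)>0$ for every $x$. The least degree of such a polynomial is the \emph{threshold degree} $\tdeg(f)$. Introduced by Minsky and Papert \cite{MP}, it measures how rich a polynomial classifier must be in order to fit $f$, and it is a basic parameter in learning theory and circuit complexity.

In the early 1990s, Wang and Williams \cite{WW} and Aspnes, Beigel, Furst and Rudich \cite{ABFR} asked for its typical value. Their conjecture, in the form recorded in \cite{BV}, is that a uniformly random $f$ satisfies
\begin{equation}\label{eq:conj}
\P\big(\lfloor n/2\rfloor\le \tdeg(f)\le\lceil n/2\rceil\big)\longrightarrow 1 .
\end{equation}
Three lines of work bear on this question.

\medskip\noindent\textbf{Counting and the lower bound.}
Representing $f$ in degree $d$ means linearly separating $N=2^n$ randomly labeled points with $D=\sum_{j\le d}\binom nj$ features. For points in general position, Cover \cite{Cover} showed that separability sets in when the ratio $\psi=D/N$ passes $1/2$. Points in special position admit fewer separable labelings. Anthony \cite{Anthony} and Alon (see \cite{Saks}) used this to prove the lower bound in \eqref{eq:conj}. Counting gives no upper bound, because the cube is far from general position: a subcube with $2^{d+1}$ points is already linearly dependent.

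\medskip\noindent\textbf{Explicit constructions.}
The best upper bound we know of is $n/2+O(\sqrt{n\log n})$, due to O'Donnell and Servedio \cite{OS}. At that degree $\psi=1-o(1)$, so twice the conjectured number of features is used. If the monomials may have any degree and may depend on $f$, then Amano \cite{Amano} showed that $0.617\cdot2^n$ of them suffice for almost every $f$. This also exceeds Cover's count.

\medskip\noindent\textbf{Precise asymptotics for margins.}
Separability thresholds and margins are known exactly for Gaussian features \cite{CS,MRSY,LS}. The analysis of Liang and Sur \cite{LS} is our starting point. They read the maximum $\ell_1$-margin off the value of a convex program, the smallest norm of the positive part of the constraint violations. They evaluate this residual by comparison with a simpler auxiliary problem. They then transfer it to non-Gaussian features by exchanging one sample at a time, each exchange being governed by a Moreau envelope of the leave-one-out problem. Their theorems do not apply to \eqref{eq:conj}. The features here are deterministic, every one of the $2^n$ constraints must hold, and at degree $\lceil n/2\rceil$ the ratio $\psi$ exceeds $1/2$ only by order $(\log N)^{-1/2}$.

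\medskip\noindent\textbf{This paper.}
We keep the residual and the sample-by-sample exchange of \cite{LS}, but exchange the \emph{loss} of a sample and leave its features alone. Convexity of the Moreau envelope then makes every exchange go in the same direction, so no error accumulates. Our contributions are as follows.
\begin{enumerate}[(i).]
\item We prove \eqref{eq:conj}, and determine the probability that $\tdeg(f)>\lceil n/2\rceil$ up to a factor $O(\sqrt n)$ in the exponent (Theorem \ref{thm:main}).
\item We prove a comparison inequality for an arbitrary design and an arbitrary convex regularizer (Theorem \ref{thm:comp}). It bounds the margin residual under random labels by a least-squares residual on a random subsample. It serves the purpose that Gordon's inequality serves for Gaussian designs.
\item We lower the number of monomials needed for almost every function to $(1/2+o(1))2^n$ (Corollary \ref{cor:density}). We also find the number of threshold functions of each degree up to a factor $2^{o(2^n)}$ (Corollary \ref{cor:count}).
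\item We extend the upper bound to partially defined functions and to dependent, biased labels. This includes any fixed function observed through random noise (Theorem \ref{thm:robust}).
\end{enumerate}
For even $n$, (i) says that the threshold degree is exactly $n/2$ with high probability. For odd $n$ there is a finer prediction, that each of the two values has limiting probability $1/2$ (see \cite{WW,Anthony}). We do not prove that refinement.

\medskip\noindent\textbf{Organization.}
Section \ref{sec:setup} fixes notation and states the results that we quote. Section \ref{sec:main} contains the main results, and Section \ref{sec:lit} discusses further literature. Section \ref{sec:sketch} outlines the argument and Section \ref{sec:disc} lists open questions. Complete proofs are in the appendices.

\section{Formal Setup and Preliminaries}\label{sec:setup}

Logarithms are natural unless a base is shown. For $0\le d\le n$ put
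\[
N=2^n,\qquad D=\sum_{j\le d}\binom nj,\qquad \psi=\frac DN,\qquad
a_x=\Big(\prod_{j\in T}x_j\Big)_{T\subseteq[n],\,|T|\le d}\in\{0,1\}^D .
\]
The real polynomials of degree at most $d$ on $\{0,1\}^n$ are the functions $x\mapsto\langle a_x,\theta\rangle$ with $\theta\in\R^D$. The standard bound $\binom{2m}{m}\ge 4^m/(2\sqrt m)$ gives
\begin{equation}\label{eq:gap}
\psi\ge\frac12+\frac1{3\sqrt n}\quad\text{if } d=\lceil n/2\rceil,\qquad
\psi\le\frac12-\frac1{3\sqrt n}\quad\text{if } d=\lfloor n/2\rfloor-1 .
\end{equation}
For fixed $\eta\in(0,1/2)$, Hoeffding's inequality shows that
\begin{equation}\label{eq:window}
\eta\le\psi\le1-\eta\quad\Longrightarrow\quad |d-n/2|=O_\eta(\sqrt n).
\end{equation}

\medskip\noindent\textbf{Linear separability.}
Given vectors $a_1,\dots,a_N\in\R^D$, a labeling $y\in\{\pm1\}^N$ is \emph{separable} if some $\theta$ has $y_i\langle a_i,\theta\rangle>0$ for all $i$. Thus $\tdeg(f)\le d$ exactly when $f$ is separable for the vectors $a_x$. We allow the following class of label distributions, due to Santha and Vazirani \cite{SV}.

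\begin{definition}
Let $q\in[1/2,1)$. Random labels $y_1,\dots,y_N$ are \emph{$q$-unpredictable} if $\P(y_k=s\mid y_1,\dots,y_{k-1})\le q$ almost surely, for every $k$ and both signs $s$.
\end{definition}

Uniform labels are the case $q=1/2$. On the cube, the points may be listed in any fixed order.

\medskip\noindent\textbf{Subsamples and nullity.}
We write $S_p$ for a random set containing each index independently with probability $p$. The \emph{nullity} of a set $B$ of indices is
\[
\nul(B)=|B|-\dim\spn_\R\{a_i:i\in B\}.
\]
It is nondecreasing in $B$. For $B\subseteq\{0,1\}^n$, let $\nu(B)$ be the same quantity with the $a_x$ regarded as vectors over $\F_2$. Reduction modulo $2$ cannot increase the rank of an integer matrix, so
\begin{equation}\label{eq:mod2}
\nul(B)\le\nu(B).
\end{equation}

\medskip\noindent\textbf{Quoted results.}
Besides standard concentration inequalities and normal approximation, we use three published results. The second is needed only for Corollary \ref{cor:count}.

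\begin{fact}[Schl\"afli; see \cite{Cover}]\label{fact:cover}
Any $N$ nonzero vectors in $\R^D$ have at most $2\sum_{i<D}\binom{N-1}{i}$ separable labelings.
\end{fact}

\begin{fact}[Zaslavsky \cite{Zas}]\label{fact:zas}
Call a set $F$ of indices a \emph{flat} if $a_i\notin\spn_\R\{a_j:j\in F\}$ for all $i\notin F$. For nonzero vectors, the number of separable labelings is at least the number of flats.
\end{fact}

\begin{fact}[Bourgain and Kalai \cite{BK}]\label{fact:BK}
For each $\eta\in(0,1/2)$ there is $c_0>0$ such that the following holds for all large $n$. Let $\mathcal A$ be an increasing family of subsets of $\F_2^n\setminus\{0\}$ that is invariant under $\mathrm{GL}_n(\F_2)$, and let $h(p)=\P(S_p\in\mathcal A)$. Then
\[
h'(p)\ge c_0\,n\log n\cdot h(p)\big(1-h(p)\big)\qquad\text{for }\eta\le p\le1-\eta .
\]
\end{fact}

Fact \ref{fact:BK} is used in this form, for the same family $\mathcal A$ as below, in the proof in \cite{KKMPSU} that Reed--Muller codes achieve capacity under block decoding.

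\section{Main Results}\label{sec:main}

\subsection{The threshold degree of a random function}

\begin{theorem}\label{thm:main}
Let $f:\{0,1\}^n\to\{\pm1\}$ be uniformly random. For all sufficiently large $n$,
\begin{equation}\label{eq:upper}
\exp\big(-2\cdot2^{n/2}\big)\le\P\big(\tdeg(f)>\lceil n/2\rceil\big)\le\exp\Big(-\frac{2^{n/2}}{30\sqrt n}\Big),
\end{equation}
and
\begin{equation}\label{eq:lower}
\P\big(\tdeg(f)<\lfloor n/2\rfloor\big)\le\exp\Big(-\frac{2^{n+1}}{9n}\Big).
\end{equation}
In particular, \eqref{eq:conj} holds.
\end{theorem}

The new assertion is the second inequality in \eqref{eq:upper}. Inequality \eqref{eq:lower} is the counting argument of Anthony and Alon.

The \emph{threshold density} of $f$ is the least number of monomials in a sign-representation of $f$, written in the $\pm1$ variables $1-2x_j$. This change of variables preserves degree, so Theorem \ref{thm:main} immediately improves the bound $0.617\cdot 2^n$ of \cite{Amano}.

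\begin{corollary}\label{cor:density}
Almost every Boolean function has threshold density at most $(1/2+O(n^{-1/2}))2^n$, with a set of monomials that does not depend on the function.
\end{corollary}

By Fact \ref{fact:cover}, the constant $1/2$ is optimal for a set of monomials fixed in advance.

\subsection{The comparison inequality}

The next result involves no structure of the cube and no limit.

\begin{theorem}\label{thm:comp}
Let $a_1,\dots,a_N\in\R^D$ be arbitrary, and let $\Psi:\R^D\to[0,\infty]$ be convex and not identically $\infty$. Let $y$ be $q$-unpredictable. Let $\varepsilon\in(0,1)$ satisfy $p:=q(1+\varepsilon)\le1$, and let $\sigma_1,\dots,\sigma_N$ be independent uniform signs, independent of $S_p$. Then
\begin{equation}\label{eq:comp}
\E\inf_\theta\Big\{\Psi(\theta)+\sum_{i=1}^N\big(1-y_i\langle a_i,\theta\rangle\big)_+^2\Big\}
\le
\E\inf_\theta\Big\{\Psi(\theta)+\sum_{i\in S_p}\Big(\frac{\sigma_i}{\varepsilon}-\langle a_i,\theta\rangle\Big)^2\Big\}.
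\end{equation}
\end{theorem}

When $\Psi$ is the convex indicator of an $\ell_1$-ball, the infimum on the left is, up to scaling, the square of the residual that determines the maximum $\ell_1$-margin in \cite{LS}. The right side is then a constrained Lasso problem. For separability we take $\Psi=0$, and the right side can be evaluated exactly.

\begin{corollary}\label{cor:comp}
In the setting of Theorem \ref{thm:comp}, let $e(y)=\min_\theta\#\{i:y_i\langle a_i,\theta\rangle\le0\}$. Then
\[
\P(y\text{ is not separable})\le\E\,e(y)\le\varepsilon^{-2}\,\E\nul(S_p).
\]
\end{corollary}

So Cover's assumption of general position can be relaxed. It is enough that a \emph{random} subsample of slightly more than half of the points be linearly independent with high enough probability.

\subsection{Random points of the cube}

No set of more than $D=\psi N$ vectors $a_x$ is independent. Random sets remain independent almost up to that size.

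\begin{proposition}\label{prop:null}
For each $\eta\in(0,1/2)$ there is $K=K(\eta)$ such that the following holds for all large $n$. If $p\ge\eta$, $\psi\le1-\eta$ and $\Delta:=\psi-p\ge K/\sqrt{n\log n}$, then
\[
\E\nul(S_p)\le\E\,\nu(S_p)\le\exp\big(-\Delta 2^d/4\big).
\]
\end{proposition}

Raising the degree by one changes $\psi$ by order $1/\sqrt n$. The gap required here is smaller by a factor $\sqrt{\log n}$, which is why the degree can be located exactly.

\subsection{The number of polynomial threshold functions}

Let $T(n,d)$ be the number of functions with $\tdeg(f)\le d$, and let $H$ be the binary entropy function, in bits.

\begin{corollary}\label{cor:count}
Uniformly in $0\le d\le n$,
\[
2^{-n}\log_2T(n,d)=H\big(\min\{\psi,1/2\}\big)+o(1).
\]
\end{corollary}

For $d=n/2-t\sqrt n+O(1)$ with $t\ge 0$ fixed, the limit is $H(\Phi(-2t))$, where $\Phi$ is the standard normal distribution function. This complements the asymptotics of Baldi and Vershynin \cite{BV} for low degrees.

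\subsection{Robustness to assumptions}

\subsubsection{Beyond uniform labels}

\begin{theorem}\label{thm:robust}
Fix $\eta\in(0,1/2)$, let $K$ be as in Proposition \ref{prop:null}, and let $n$ be large. Let $f$ be $q$-unpredictable with $q\le1-\eta$. Independently of $f$, let $X$ contain each point of the cube independently with probability $r$. Suppose that
\[
rq\ge\eta,\qquad\psi\le1-\eta,\qquad\Gamma:=\psi-rq\ge\frac{2K}{\sqrt{n\log n}} .
\]
Then, with probability at least $1-\exp(-\Gamma2^d/10)$, some polynomial of degree at most $d$ sign-represents $f$ on $X$.
\end{theorem}

Taking $q=1/2$ shows that, in this range, polynomial classifiers fit two random examples per coefficient, which is the maximum allowed by Fact \ref{fact:cover}. Taking $r=1$ and using the Berry--Esseen theorem gives a smoothed bound. If \emph{any} Boolean function has each value flipped independently with a fixed probability $1-q\in(0,1/2]$, then with high probability the result has threshold degree at most
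\[
\frac n2+\frac12\Phi^{-1}(q)\sqrt n+O_q(1).
\]

\subsubsection{At the critical ratio}

For odd $n$ and $d=(n-1)/2$ we have $\psi=1/2$ exactly. By Fact \ref{fact:cover}, at most half of all functions have a representation of this degree. An approximate representation nevertheless exists.

\begin{proposition}\label{prop:odd}
Let $n$ be odd and $f$ uniformly random. The least number of points $x$ with $f(x)g(x)\le0$, over polynomials $g$ of degree at most $(n-1)/2$, has expectation $O(2^n/n)$.
\end{proposition}

\section{Related Literature}\label{sec:lit}

\noindent\textbf{Universality for convex problems.}
The Lindeberg argument of \cite{LS} builds on the leave-one-out analysis of Hu and Lu \cite{HL}. Both exchange independent random feature vectors and control each exchange by a Taylor expansion. Dudeja, Sen and Lu \cite{DSL} treat regularized regression with nearly deterministic designs, assuming that the off-diagonal entries of the Gram matrix and its powers are of order $N^{-1/2+o(1)}$. The cube is much more coherent. For $d=\lceil n/2\rceil$, the orthogonal projection onto polynomials of degree at most $d$ has entries $2^{-n}\binom{n-1}{d}\asymp(\log N)^{-1/2}$ between neighboring points. Theorem \ref{thm:comp} needs no incoherence, at the price of being one-sided.

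\medskip\noindent\textbf{Hyperplane arrangements.}
Winder \cite{Winder} and Zaslavsky \cite{Zas} expressed the number of separable labelings through the ranks of subsets of the vectors. For uniform labels, the broken-circuit form of that count also relates separability to independence of a random half of the vectors. Theorem \ref{thm:comp} is an analytic counterpart, which accommodates margins, regularizers and non-uniform labels. Counting flats to bound the number of threshold functions goes back to Zuev \cite{Zuev}. Baldi and Vershynin \cite{BV} combined it with results on Reed--Muller codes of low degree from \cite{ASW}.

\medskip\noindent\textbf{Reed--Muller codes and erasures.}
The condition $\nu(B)=0$ says that the Reed--Muller code of order $n-d-1$ corrects the erasure pattern $B$. Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KKMPSU} proved that these codes achieve capacity, by combining an area identity with sharp threshold theorems. Lemma \ref{lem:mean} is their argument with the rate retained. The idea of passing from bit errors to block errors through the support sizes of subcodes is due to Pfister, Sprumont and Z\'emor \cite{PSZ}, following Tillich and Z\'emor \cite{TZ}. Wei \cite{Wei} determined those support sizes exactly, and Lemma \ref{lem:support} is a convenient estimate for them. Proposition \ref{prop:null} combines these ideas. We prove it in full because we need a gap $o(n^{-1/2})$ together with a very small error probability.

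\section{Proof Sketch for Theorem \ref{thm:main}}\label{sec:sketch}

Take $d=\lceil n/2\rceil$.

\medskip\noindent\textbf{Step 1: Reduction to a convex residual.}
As in \cite{LS}, consider
\[
\xi^2=\inf_\theta\sum_x\big(1-f(x)\langle a_x,\theta\rangle\big)_+^2 .
\]
If $\tdeg(f)>d$, every $\theta$ misclassifies some point, and so $\xi^2\ge1$. It therefore suffices to make $\E\xi^2$ small. Since the sum has $2^n$ terms, even a small error per sample would be too costly.

\medskip\noindent\textbf{Step 2: Reduction to an auxiliary problem.}
Remove one sample $x$, and let $m(s)$ be the Moreau envelope that measures the cost of pulling $\langle a_x,\theta\rangle$ toward $s$. Typically one of the two labels agrees with the leave-one-out prediction and costs nothing. The other acts as an equality constraint. A randomly labeled inequality thus resembles an equality that is present half of the time. Convexity of $m$ turns this resemblance into an exact inequality (Lemma \ref{lem:swap}). Exchanging all samples gives
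\[
\E\xi^2\le\varepsilon^{-2}\,\E\nul(S_{(1+\varepsilon)/2}),
\]
and we take $\varepsilon\asymp n^{-1/2}$.

\medskip\noindent\textbf{Step 3: The nullity is a small fraction of $N$.}
The real vectors $a_x$ need not have many symmetries beyond those of the cube. Modulo $2$ they acquire the symmetry of the full affine group of $\F_2^n$, so Fact \ref{fact:BK} applies. It shows that the nullity is at most $N2^{-10\sqrt{n\log n}}$ at a density slightly above $(1+\varepsilon)/2$.

\medskip\noindent\textbf{Step 4: Removing the last dependencies.}
A space of dependencies of such small dimension has a support at least $n^3$ times larger than its dimension (Lemma \ref{lem:support}). Deleting any point of the support lowers the dimension by one. A slight random thinning therefore destroys all dependencies, except with doubly exponentially small probability (Lemma \ref{lem:thin}).

\begin{remark}
The factor $\log n$ in Fact \ref{fact:BK} is needed only to make Steps 3 and 4 meet within a gap $o(n^{-1/2})$. With the more elementary bound $h'\ge c\,n\,h(1-h)$ of \cite{FK}, the same proof requires a gap of order $\sqrt{(\log n)/n}$ and gives degree $n/2+O(\sqrt{\log n})$.
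\end{remark}

\section{Discussion}\label{sec:disc}

Polynomial classifiers on the cube reach Cover's capacity precisely enough to determine the threshold degree of almost every function, exactly for even $n$ and up to two values for odd $n$. The reduction to a rank problem holds for every design, so it can be used wherever random subsamples are known to be independent.

Three questions remain. (a) For odd $n$, do the two values each have limiting probability $1/2$? For points in general position the transition in $\psi$ has width $N^{-1/2}$, far below the resolution of Proposition \ref{prop:null}. (b) How large is the margin at degree $\lceil n/2\rceil$? Theorem \ref{thm:comp} reduces a lower bound to the conditioning of random submatrices, but rank modulo $2$ says little about conditioning. (c) What is the typical threshold density when the monomials may depend on the function?

\appendix

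\section{Main Proofs}

\subsection{The Comparison Inequality}

\begin{lemma}[One exchange]\label{lem:swap}
Let $m:\R\to[0,\infty)$ be convex with $\inf m=0$. Put $m_+=\inf_{s\ge1}m(s)$ and $m_-=\inf_{s\le-1}m(s)$. For $\varepsilon\in(0,1)$,
\[
m_++m_-\le\frac{1+\varepsilon}{2}\big(m(1/\varepsilon)+m(-1/\varepsilon)\big).
\]
\end{lemma}

\begin{proof}
Write $c=1/\varepsilon>1$. Suppose first that $m_+=0$. Since $-1=\frac{1+\varepsilon}2(-c)+\frac{1-\varepsilon}2c$, convexity gives
\[
m_-\le m(-1)\le\frac{1+\varepsilon}2m(-c)+\frac{1-\varepsilon}2m(c),
\]
which implies the claim. The case $m_-=0$ is symmetric.

Otherwise $m_+$ and $m_-$ are both positive. As $m$ is continuous with infimum zero, it vanishes at some $s_0\in[-1,1]$. Convexity on $[s_0,c]$ gives
\[
m_+\le m(1)\le\frac{1-s_0}{c-s_0}\,m(c)\le\frac{2}{c+1}\,m(c)=\frac{2\varepsilon}{1+\varepsilon}\,m(c)\le\frac{1+\varepsilon}2\,m(c).
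\]
In the same way $m_-\le\frac{1+\varepsilon}2m(-c)$. Add the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $b_i$ be the indicator of $i\in S_p$, and take $(b,\sigma)$ independent of $y$. Define the two losses
\[
u_i(\theta)=\big(1-y_i\langle a_i,\theta\rangle\big)_+^2,\qquad v_i(\theta)=b_i\big(\sigma_i/\varepsilon-\langle a_i,\theta\rangle\big)^2,
\]
and the hybrid values
\[
V_k=\inf_\theta\Big\{\Psi(\theta)+\sum_{i\le k}u_i(\theta)+\sum_{i>k}v_i(\theta)\Big\},\qquad 0\le k\le N .
\]
These are finite, and \eqref{eq:comp} states that $\E V_N\le\E V_0$. We show that $\E V_k\le\E V_{k-1}$ for every $k$.

Condition on the $\sigma$-field $\mathcal G$ generated by $(y_i)_{i<k}$ and $(b_i,\sigma_i)_{i>k}$. This fixes the leave-one-out objective $L=\Psi+\sum_{i<k}u_i+\sum_{i>k}v_i$. Its centered Moreau envelope along $a_k$ is
\[
m(s)=\inf_\theta\big\{L(\theta)+(s-\langle a_k,\theta\rangle)^2\big\}-\inf L .
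\]
This function is finite and nonnegative, and $\inf m=0$. It is convex because the expression in braces is jointly convex in $(s,\theta)$.

We have $(1-t)_+^2=\inf_{s\ge1}(s-t)^2$ and $(1+t)_+^2=\inf_{s\le-1}(s-t)^2$. Hence $V_k-\inf L$ equals $m_+$ if $y_k=1$, and $m_-$ if $y_k=-1$. Each label has conditional probability at most $q$ given $\mathcal G$, so
\[
\E[V_k\mid\mathcal G]-\inf L\le q\,(m_++m_-).
\]
On the other hand, $V_{k-1}-\inf L=b_k\,m(\sigma_k/\varepsilon)$, and $(b_k,\sigma_k)$ is independent of $\mathcal G$. Therefore
\[
\E[V_{k-1}\mid\mathcal G]-\inf L=\frac{q(1+\varepsilon)}2\big(m(1/\varepsilon)+m(-1/\varepsilon)\big).
\]
Lemma \ref{lem:swap} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comp}]
A labeling that is not separable has $e(y)\ge1$. Take $\Psi=0$ in \eqref{eq:comp}. Every misclassified sample contributes at least $1$, so the infimum on the left is at least $e(y)$.

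Given $S_p=B$, the infimum on the right is $\varepsilon^{-2}\|\Pi\sigma_B\|_2^2$. Here $\Pi$ is the orthogonal projection of $\R^B$ onto the complement of the subspace $\{(\langle a_i,\theta\rangle)_{i\in B}:\theta\in\R^D\}$. Averaging over $\sigma$ gives $\varepsilon^{-2}\operatorname{tr}\Pi=\varepsilon^{-2}\nul(B)$.
\end{proof}

\subsection{A First Bound on the Nullity}

From now on $\eta$ is fixed, $c_0$ is the constant of Fact \ref{fact:BK}, and $n$ is large in terms of $\eta$.

\begin{lemma}\label{lem:mean}
If $\delta>0$, $p\ge\eta$ and $p+2\delta\le\psi\le1-\eta$, then
\[
\E\,\nu(S_p)\le N\delta^{-1}\exp(-c_0\,\delta\, n\log n).
\]
\end{lemma}

\begin{proof}
Identify the cube with $\F_2^n$. The vector $a_x$ lies in the $\F_2$-span of $\{a_z:z\in B\}$ if and only if every polynomial over $\F_2$ of degree at most $d$ that vanishes on $B$ also vanishes at $x$. Invertible affine maps of $\F_2^n$ preserve this space of polynomial functions. Consequently the increasing family
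\[
\mathcal A=\big\{B\subseteq\F_2^n\setminus\{0\}:\ a_0\in\spn_{\F_2}\{a_z:z\in B\}\big\}
\]
is invariant under $\mathrm{GL}_n(\F_2)$. Let $h(t)=\P(S_t\setminus\{0\}\in\mathcal A)$, a nondecreasing function of $t$. We have $0<h(t)<1$ on $(0,1)$, because $a_0\ne0$ and, since $d<n$, $\sum_xa_x=0$ over $\F_2$.

Adding $x$ to a set raises $\nu$ by one if $a_x$ is in the span of the set, and leaves $\nu$ unchanged otherwise. Differentiating the product measure and using invariance under translations gives
\[
\frac{d}{dt}\,\E\,\nu(S_t)=N\,h(t).
\]
The $D$ monomials are linearly independent functions over $\F_2$, so the whole cube has nullity $N-D$. Thus $\int_0^1h=1-\psi$. By monotonicity, $1-\psi\ge(1-\psi+\delta)\,h(\psi-\delta)$, that is,
\[
\frac{h(\psi-\delta)}{1-h(\psi-\delta)}\le\frac{1-\psi}{\delta}\le\frac1\delta .
\]
By Fact \ref{fact:BK}, the derivative of $\log\frac h{1-h}$ is at least $c_0n\log n$ on $[p,\psi-\delta]$. This interval has length at least $\delta$, so $h(p)\le\delta^{-1}\exp(-c_0\delta n\log n)$. Finally, $\E\,\nu(S_p)=N\int_0^ph\le Nh(p)$.
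\end{proof}

\subsection{Supports of Dependencies and Thinning}

For $B\subseteq\{0,1\}^n$ and any integer $d$, let $\mathcal K_d(B)$ be the space of functions $u:\{0,1\}^n\to\F_2$ that vanish outside $B$ and satisfy $\sum_xu(x)g(x)=0$ for every polynomial $g$ over $\F_2$ of degree at most $d$. For $d<0$ the last condition is empty. For $0\le d\le n$, this is the space of linear dependencies among $\{a_x:x\in B\}$, and its dimension is $\nu(B)$.

\begin{lemma}[Small sets carry few dependencies]\label{lem:support}
For all $z\ge1$, all integers $d$ and all $B\subseteq\{0,1\}^n$,
\begin{equation}\label{eq:supp}
\dim\mathcal K_d(B)\le z^{-d-1}\,|B|^{\log_2(1+z)} .
\end{equation}
In particular, for $0\le d\le n$ and $B\neq\emptyset$:
\begin{enumerate}[(a)]
\item if $\nu(B)\ge1$, then $|B|\ge2^{d+1}$;
\item if $d+1-\frac12\log_2|B|\ge\alpha\ge0$, then $\nu(B)\le|B|\exp(-2\alpha^2/n)$.
\end{enumerate}
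\end{lemma}

\begin{proof}
Put $\gamma=\log_2(1+z)\ge1$ and induct on $n$, for all $d$ simultaneously. For $n=0$ the dimension is $1$ if $B$ is nonempty and $d\le-1$, and it is $0$ otherwise. So \eqref{eq:supp} holds.

For $n\ge1$ and $j\in\{0,1\}$, let $B_j=\{x':(x',j)\in B\}$ and $u_j=u(\cdot,j)$. Let $u\in\mathcal K_d(B)$. Testing against polynomials that do not involve $x_n$ shows that $u_0+u_1\in\mathcal K_d(B_0\cup B_1)$. If $u_0+u_1=0$, then $u_1$ determines $u$ and vanishes outside $B_0\cap B_1$. Testing against $x_ng(x')$ with $\deg g\le d-1$ then shows that $u_1\in\mathcal K_{d-1}(B_0\cap B_1)$. Hence
\[
\dim\mathcal K_d(B)\le\dim\mathcal K_d(B_0\cup B_1)+\dim\mathcal K_{d-1}(B_0\cap B_1)\le z^{-d-1}\big(v^\gamma+zw^\gamma\big),
\]
where $v=|B_0\cup B_1|\ge w=|B_0\cap B_1|$ and $v+w=|B|$. The function $t\mapsto(t+1)^\gamma-t^\gamma$ is nondecreasing and equals $z$ at $t=1$. Evaluating it at $v/w$ gives $v^\gamma+zw^\gamma\le(v+w)^\gamma$, and this is trivial when $w=0$. This proves \eqref{eq:supp}.

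With $k=\log_2|B|\le n$, the right side of \eqref{eq:supp} is $z^{-d-1}(1+z)^k$. It tends to zero as $z\to\infty$ if $k<d+1$, which proves (a). For (b), put $z=e^t$ with $t\ge0$ and use $(1+e^t)/2\le e^{t/2+t^2/8}$. This gives
\[
\nu(B)/|B|\le\exp(-t\alpha+nt^2/8).
\]
Choose $t=4\alpha/n$.
\end{proof}

Set $\ell=10\sqrt{n\log n}$.

\begin{lemma}[Thinning]\label{lem:thin}
Suppose $\eta\le\psi\le1-\eta$ and $\nu(B)\le N2^{-\ell}$. Let $B(t)$ retain each point of $B$ independently with probability $e^{-t}$. Then
\[
\P\big(\nu(B(t))\ge1\big)\le\exp\big(-2^d(t-4n^{-2})\big).
\]
\end{lemma}

\begin{proof}
Consider any $C\subseteq B$ with $\nu(C)=j\ge1$, so that $j\le N2^{-\ell}$. Let $C^\circ$ be the union of the supports of the elements of $\mathcal K_d(C)$. Then $\nu(C^\circ)=j$. Deleting a point of $C$ lowers $\nu$ by one if the point is in $C^\circ$, and has no effect on $\nu$ otherwise. We claim that
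\begin{equation}\label{eq:rate}
|C^\circ|\ge w_j:=\max\{2^{d+1},\,n^3j\}.
\end{equation}
The bound $|C^\circ|\ge2^{d+1}$ is Lemma \ref{lem:support}(a). If $|C^\circ|\ge N2^{-\ell/2}$, then $|C^\circ|\ge2^{\ell/2}j\ge n^3j$. Otherwise, \eqref{eq:window} gives
\[
d+1-\tfrac12\log_2|C^\circ|\ge\ell/4-O_\eta(\sqrt n)\ge2\sqrt{n\log n},
\]
and Lemma \ref{lem:support}(b) gives $j\le n^{-8}|C^\circ|$. This proves \eqref{eq:rate}.

Realize $B(t)$ as the Markov chain in which each point is deleted at rate one. Let $\lambda=2^d$, and define
\[
G(0)=0,\qquad G(j)=\prod_{i=1}^j\Big(1-\frac\lambda{w_i}\Big)^{-1}\quad(1\le j\le N).
\]
For $j\ge1$ we have $G(j)\ge1$ and $G(j)-G(j-1)\ge(\lambda/w_j)G(j)$. By \eqref{eq:rate}, whenever the nullity is $j\ge1$ it drops to $j-1$ at rate at least $w_j$. Therefore
\[
\frac d{dt}\,\E\,G\big(\nu(B(t))\big)\le-\lambda\,\E\,G\big(\nu(B(t))\big).
\]
Since $\lambda/w_i\le1/2$, for all $1\le j\le N$,
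\[
\log G(j)\le2\lambda\sum_{i\le N}\frac1{w_i}\le\frac{2\lambda(1+\log N)}{n^3}\le\frac{4\lambda}{n^2}.
\]
It follows that $\P(\nu(B(t))\ge1)\le\E\,G(\nu(B(t)))\le\exp(-\lambda t+4\lambda n^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
The first inequality is \eqref{eq:mod2}. Take $K=30/c_0$, and put $\delta=\Delta/3$ and $p_1=p+\delta$. Then $p_1+2\delta=\psi$ and $c_0\delta n\log n\ge\ell$. For large $n$ we also have $\delta^{-1}\le n$, so Lemma \ref{lem:mean} gives
\[
\E\,\nu(S_{p_1})\le Nn\,e^{-\ell}\le N2^{-\ell-1}.
\]
Adding or deleting one point changes $\nu$ by at most one. By the bounded differences inequality,
\[
\P\big(\nu(S_{p_1})>N2^{-\ell}\big)\le\exp\big(-N2^{-2\ell-1}\big).
\]
We obtain $S_p$ by thinning $S_{p_1}$ for time $t=\log(p_1/p)\ge\delta$. Applying Lemma \ref{lem:thin} conditionally on $S_{p_1}$, and using $\nu\le N$, we get
\[
\E\,\nu(S_p)\le N\exp\big(-N2^{-2\ell-1}\big)+N\exp\big(-2^d(\Delta/3-4n^{-2})\big).
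\]
Here $N2^{-2\ell-1}=2^{n-o(n)}$ and $n^{-2}=o(\Delta)$, while $\Delta2^d=2^{n/2+O_\eta(\sqrt n)}$ by \eqref{eq:window}. The right side is therefore at most $\exp(-\Delta2^d/4)$ for large $n$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:robust} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:robust}]
Let $\varepsilon=\eta\Gamma$ and $p=q(1+\varepsilon)$. Then $p\le(1-\eta)(1+\eta)\le1$ and $rp\le rq+\Gamma/2$.

Given $X$, the labels on $X$ are still $q$-unpredictable, by averaging over the labels outside $X$. Apply Corollary \ref{cor:comp} to the vectors $\{a_x:x\in X\}$ and then average over $X$. A subsample of $X$ at rate $p$ has the law of $S_{rp}$. By monotonicity of the nullity, and Proposition \ref{prop:null} with $\Delta=\Gamma/2$, the probability that no representation exists is at most
\[
\varepsilon^{-2}\,\E\nul(S_{rp})\le\varepsilon^{-2}\,\E\nul(S_{rq+\Gamma/2})\le(\eta\Gamma)^{-2}\exp(-\Gamma2^d/8).
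\]
For large $n$ we have $\Gamma\ge1/n$ and, by \eqref{eq:window}, $\Gamma2^d\ge2^{n/3}$. So the last expression is at most $\exp(-\Gamma2^d/10)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:robust} with $\eta=1/4$, $q=1/2$, $r=1$ and $d=\lceil n/2\rceil$. For large $n$ we have $\psi\le3/4$ and, by \eqref{eq:gap},
\[
\Gamma\ge\frac1{3\sqrt n}\ge\frac{2K}{\sqrt{n\log n}} .
\]
This gives the second inequality in \eqref{eq:upper}.

For the first, fix a subcube of dimension $d+1$, and let $\chi$ be the parity of its free coordinates. Every polynomial $g$ of degree at most $d$ satisfies $\sum\chi(x)g(x)=0$, where the sum is over the subcube. So $\tdeg(f)>d$ whenever $f=\chi$ on the subcube. This event has probability $2^{-2^{d+1}}\ge\exp(-2\cdot2^{n/2})$, since $2^{d+1}\le2^{3/2}2^{n/2}$ and $2^{3/2}\log2<2$.

Finally, take $d=\lfloor n/2\rfloor-1$. Fact \ref{fact:cover}, \eqref{eq:gap} and Hoeffding's inequality give
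\[
\P(\tdeg(f)\le d)\le\P\big(\mathrm{Bin}(N-1,1/2)\le D-1\big)\le\exp\Big(-\frac{2N}{9n}\Big),
\]
which is \eqref{eq:lower}.
\end{proof}

\section{Extended Derivations}

\begin{proof}[Proof of Corollary \ref{cor:count}]
If $\psi>1/2$, then $d\ge\lceil n/2\rceil$, and Theorem \ref{thm:main} gives $2^{N-1}\le T(n,d)\le2^N$ for large $n$. Suppose that $\psi\le1/2$. Fact \ref{fact:cover} and the entropy bound on binomial sums give $T(n,d)\le2^{1+NH(\psi)}$.

For the lower bound, fix $\eta\in(0,1/4)$. If $\psi<2\eta$, then trivially $\log_2T(n,d)\ge0\ge N(H(\psi)-H(2\eta))$. Otherwise put $p=\psi-\eta\ge\eta$. The event $a_x\in\spn_\R\{a_z:z\in S_p\setminus\{x\}\}$ is independent of whether $x\in S_p$. If it occurs and $x\in S_p$, then $\nul(S_p)\ge1$. Thus Proposition \ref{prop:null} and \eqref{eq:window} give
\[
\P(S_p\text{ is not a flat})\le N\,\frac{1-p}p\,\P\big(\nul(S_p)\ge1\big)\le\frac N\eta\exp(-\eta2^d/4)\longrightarrow0 .
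\]
With probability tending to one, $S_p$ is therefore a flat whose size is within $N^{2/3}$ of $pN$. Each set of such a size has probability at most $2^{-NH(p)+O_\eta(N^{2/3})}$. So there are at least $2^{NH(p)-O_\eta(N^{2/3})}$ flats, and Fact \ref{fact:zas} gives the same lower bound on $T(n,d)$. By concavity, $H(p)\ge H(\psi)-H(\eta)$. All estimates are uniform in $d$. Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:odd}]
Here $d=(n-1)/2$ and $\psi=1/2$. Take $\eta=1/4$ and set
\[
\delta=\frac4{c_0n},\qquad r=1-8\delta,\qquad\varepsilon=4\delta .
\]
Then $r(1+\varepsilon)/2\le1/2-2\delta$. Let $X$ contain each point independently with probability $r$, independently of $f$. Count every point outside $X$ as an error, and apply Corollary \ref{cor:comp} on $X$. By \eqref{eq:mod2} and Lemma \ref{lem:mean}, the expected minimum number of errors is, for large $n$, at most
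\[
8\delta N+\varepsilon^{-2}\,\E\,\nu(S_{1/2-2\delta})\le8\delta N+\frac{N}{16\,\delta^3n^4}=O(N/n).\qedhere
\]
\end{proof}

\end{document}
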